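\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\let\hat=\widehat
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title{A finite order theorem for isomonodromic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that isomonodromic tau functions on the Riemann sphere, and the solutions of the corresponding nonlinear equations, have finite order of growth along every algebraic curve in the space of times. The rank, the number of poles and the monodromy data are arbitrary, and the irregular singularities may be ramified or have repeated eigenvalues. Our bound for the order is computed from the poles and the exponential factors. For the Painlev\'e equations I, II and IV, it gives the optimal values $5/2$, $3$ and $4$ found by Boutroux, Shimomura and Steinmetz. We also bound the Jimbo--Miwa--Ueno tau function in all its subleading times at once, and we deduce a transcendence theorem for the values of isomonodromic families.
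\end{abstract}
\maketitle

Let
\begin{equation}\label{system}\tag{$\ast$}
\frac{\partial Y}{\partial z}=A(z,t)\,Y
\end{equation}
be a family of linear differential systems, rational in $z$, whose monodromy and Stokes data do not depend on $t$. The coefficients of $A$ then satisfy nonlinear differential equations in $t$. The Painlev\'e equations, the Schlesinger and Garnier systems with their degenerations, and the equations of semisimple Frobenius manifolds all arise in this way. When the leading term of $A$ at each pole is generic, Jimbo, Miwa and Ueno \cite{JMU} attached to the family a \textit{tau function} $\tau$. By the work of Miwa \cite{Miwa}, Malgrange \cite{Mal} and Palmer \cite{Pal}, $\tau$ is holomorphic and $A$ is meromorphic on the universal cover of the space of times. Meromorphy alone does not control growth: the equation $yy''=y'^2+yy'$ has only entire solutions, and $\exp(\exp t)$ is one of them. This raises the following
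\begin{question}\label{mainquestion}
Do the solutions and the tau functions of isomonodromy equations have finite order of growth?
\end{question}
For the Painlev\'e equations I, II and IV, the upper bounds $5/2$, $3$ and $4$ for the order go back to Boutroux \cite{Bou}. Complete proofs were given about ninety years later by Shimomura \cite{Shi1} and Steinmetz \cite{Ste1}; see also \cite{HL}, \cite{GLS}, \cite{Ste2}, and \cite{Shi2} for the equations III and V. These proofs analyse each second order equation through its own approximate first integral. For equations of higher order, the published results known to us are of a different kind. They are lower bounds, as in \cite{Shi3}, or asymptotic formulas for particular classes of solutions, obtained by the methods of \cite{FIKN}.

This paper answers question \ref{mainquestion} in every rank, with no assumption on the monodromy data. Let $a_0=\infty,a_1,\dots,a_p$ be the poles of \eqref{system}. We use the local coordinate $x=1/z$ at $a_0$ and $x=z-a_i$ at the other poles. Let $Q_i(x,t)$ be the diagonal matrix of exponential factors at $a_i$. Its entries may involve fractional powers of $x$, and they may be repeated. The precise definition of an isomonodromic family is in \ref{families}. By the theorems just quoted, it covers every solution of the Jimbo--Miwa--Ueno equations.

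Near a point at infinity of an algebraic curve in the space of times, the $a_i$ and the coefficients of the $Q_i$ are convergent Puiseux series in $1/t$. Our main result deals with this situation.
\begin{theorem}\label{main}
Consider an isomonodromic family over the universal cover of $\{|t|>r_0\}$. Suppose that the $a_i$ and the coefficients of the $Q_i$ are convergent Puiseux series in $1/t$. Then there is a number $\sigma>0$, depending only on the $a_i$ and the $Q_i$, with the following property. For every coefficient $y$ of $A$, the functions $\tau$ and $\tau^2y$ are holomorphic, and on every sector of finite opening in $\{|t|\geq 2r_0\}$ we have
\[
|\tau(t)|+|\tau(t)^2y(t)|\leq \exp(C|t|^{\sigma})
\]
for some constant $C$. The number of poles of $y$ in such a sector with $|t|\leq r$ is $O(r^\sigma)$.
\end{theorem}
In particular, if the family is defined over the whole plane, then $\tau$ is an entire function of order at most $\sigma$, and the Nevanlinna characteristic of $y$ is $O(r^\sigma)$.

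To compute $\sigma$, let us write $\deg$ for the degree in $t$ of a Puiseux series, with $\deg 0=-\infty$. We call a tuple of rationals $(\delta_0,\dots,\delta_p)$ \textit{adapted} if
\begin{enumerate}
\item for $1\leq i\leq p$, we have $\deg a_i\leq\delta_0$ and $-\delta_i\leq\delta_0$, and also $-\delta_i\leq\deg(a_i-a_j)$ for $1\leq j\leq p$, $j\neq i$;
\item for $0\leq i\leq p$ and every non zero difference $q$ of two entries of $Q_i$, the coefficient of the most polar power of $w$ in $q(t^{-\delta_i}w,t)$ has degree $\geq 0$, and no other coefficient has larger degree.
\end{enumerate}
Every tuple with large enough entries is adapted. Theorem \ref{main} therefore follows from the more precise
\begin{theorem}\label{refined}
Let $(\delta_0,\dots,\delta_p)$ be adapted. Let $\rho>0$ be an upper bound for the degrees of the coefficients of the $Q_i(t^{-\delta_i}w,t)$. Let $\kappa\geq0$ be an upper bound for the numbers $\delta_i+\deg(t\,da_i/dt)$, $1\leq i\leq p$. Then theorem \ref{main} holds with $\sigma=2\rho+\kappa$. If the poles do not move, it holds with $\sigma=2\rho$.
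\end{theorem}
For the Painlev\'e equations I, II and IV, the entries of $Q_0$ are linear combinations of $z^{5/2}$ and $tz^{1/2}$, of $z^3$ and $tz$, and of $z^2$ and $tz$ respectively \cite{JM}. We can take $\delta_0=1/2,\,1/2,\,1$, and we find $2\rho=5/2,\,3,\,4$. These orders are attained \cite{Ste2}. Theorem \ref{refined} ignores multiplicities, so the same exponents hold when $Q_0$ is replaced by $Q_0\otimes 1_m$, as for the matrix Painlev\'e systems \cite{Kaw}.

Another example is the system $A=U+\sum_i A_i/(z-a_i)$ of \cite{JMMS}, with fixed $a_i$ and with $U$ diagonal and affine in $t$. Here we take all $\delta_i=0$, and we get $\sigma=2$ in every rank. For $p=1$, this bounds the growth of the equations of an arbitrary semisimple Frobenius manifold \cite{Dub} along lines in the canonical coordinates.

The method also applies to several times. In the setting of \cite{JMU}, we have $Q_i=\sum_{k=1}^{r_i}T_{i,k}x^{-k}$, where the $T_{i,k}$ are diagonal and $T_{i,r_i}$ has distinct eigenvalues. Fix the $a_i$ and the $T_{i,r_i}$. The \textit{subleading times} $t=(T_{i,k})_{1\leq k<r_i}$ range over an affine space $\C^m$. Put
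\[
\langle t\rangle=1+\sum_i\sum_{1\leq k<r_i}\|T_{i,k}\|^{r_i/(r_i-k)}.
\]
\begin{theorem}\label{several}
For every solution of the Jimbo--Miwa--Ueno equations in the subleading times, and every coefficient $y$ of $A$, there is a constant $C$ such that
\[
|\tau(t)|+|\tau(t)^2y(t)|\leq\exp\big(C\langle t\rangle^2\big)\qquad\text{for all }t\in\C^m.
\]
\end{theorem}
The proofs use the description of tau functions by the Grassmannian of Sato and Segal--Wilson \cite{SW}, \cite{PS}. For isomonodromy, this point of view is developed in \cite{Mal}, \cite{Pal} and \cite{CGL}, and the operator $Z$ below is of the kind used in \cite{CGL}.

Around each pole we draw a disc whose radius depends on $t$, small enough for the leading terms of the exponential factors to dominate. Over these discs, the bundle has frames which differ from the flat frames by at most $e^{CR}$ near the boundary, where $R$ is roughly the size of the $Q_i$ there. The sections defined outside the discs give a point $W$ of the Grassmannian. The tau function is one Pl\"ucker coordinate of a vector lying above $W$.

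We estimate the norm of this vector. Unlike $d\log\tau$, the logarithmic derivative of the norm has no poles. Up to a smaller term, it is the trace of a first order operator against the difference of two orthogonal projections. We show in \ref{approximation}, with H\"ormander's $L^2$ estimate, that this difference is negligible on all but $O(R)$ Fourier modes. Each remaining mode contributes $O(R)$, and this accounts for the factor $2$ in $2\rho$. No asymptotic solution of the Riemann--Hilbert problem is needed, so all monodromy data are treated together.

Finite order is the analytic hypothesis in the transcendence criterion of Schneider, Lang and Bombieri \cite{Bom}. Theorem \ref{several} thus has the following arithmetic consequence.
\begin{theorem}\label{values}
In the situation of theorem \ref{several}, let $K$ be a number field containing $a_1,\dots,a_p$ and the entries of the $T_{i,r_i}$. Suppose that $A$ is not rational in $t$. Then the points $t\in K^m$ at which $A$ is defined and has all its coefficients in $K$ lie on an algebraic hypersurface of $\C^m$.
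\end{theorem}
We do not claim that the exponent of theorem \ref{refined} is always optimal. It can increase when a pole moves quickly compared with the radius of its disc, or when two exponential factors coalesce.
\begin{question}
Does theorem \ref{refined} hold with $\kappa=0$, and without asking the leading coefficients to have degree $\geq0$?
\end{question}

\section{Notations}
In what follows, $B$ is a simply connected complex manifold, matrices have size $n\times n$, and $1$ also denotes the identity matrix.

\subsection{}\label{types}
Let $a_0=\infty$, and let $a_1,\dots,a_p$ be holomorphic functions on $B$ with distinct values at every point. At each $a_i$, with the local coordinate $x$ of the introduction, we fix a \textit{formal type}
\[
E_i(x,t)=x^{L_i}x^{N_i}e^{Q_i(x,t)}.
\]
Here $L_i$ and $N_i$ are constant matrices. The matrix $Q_i$ is diagonal, and its entries are finite sums $\sum c_\mu(t)x^{-\mu}$ with $\mu\in\Q_{>0}$ and $c_\mu\in\mathcal O(B)$. By a \textit{difference} of $Q_i$, we mean a difference $q$ of two entries which is not identically zero. We write $\mu(q)$ for its pole order. We assume that
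\begin{enumerate}
\item $N_i=0$ or $Q_i=0$;
\item a turn around $x=0$ multiplies $E_i$ on the right by a constant matrix;
\item the leading coefficient of every difference vanishes nowhere on $B$.
\end{enumerate}
The factor $x^{N_i}$ allows for resonant Fuchsian points. By (2), the logarithmic derivatives $dE_i\,E_i^{-1}$ are single valued. They have moderate growth, so they are Laurent polynomials in $x$.

\subsection{}\label{families}
Let $\Theta\neq B$ be a closed analytic subset of $B$. Let $\mathcal U$ be the set of $(z,t)\in\C\times B$ with $z\neq a_1(t),\dots,a_p(t)$. An \textit{isomonodromic family over $B$} consists of an invertible holomorphic matrix $Y$, defined on the part of the universal cover of $\mathcal U$ which lies above $B\setminus\Theta$, and of formal series
\[
\hat H_i\in\GL_n\big(\mathcal O(B\setminus\Theta)[[x]]\big),\qquad 0\leq i\leq p,
\]
subject to the following conditions.
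\begin{itemize}
\item[(a)] Deck transformations multiply $Y$ on the right by constant matrices.
\item[(b)] Fix $i$, a direction $\theta\in\R$, a point $t_0\notin\Theta$ and a branch of $Y$. Then there is a constant matrix $\Gamma$ such that $Y\Gamma E_i^{-1}$ is asymptotic to $\hat H_i$ as $x\to0$, uniformly for $(\arg x,t)$ near $(\theta,t_0)$.
\item[(c)] $\hat H_0(0,t)=1$.
\end{itemize}
Conditions (a) and (b) say that the monodromy and the Stokes data are constant. Condition (c) is a normalization, obtained by multiplying $Y$ on the left by a function of $t$. Note that the existence of the family on all of $B\setminus\Theta$ is part of the definition.

The matrix $A=\partial_zY\,Y^{-1}$ is single valued, and at $a_i$ it has the expansion
\begin{equation}\label{expansionA}
A\,dz=\big(\partial_x\hat H_i\,\hat H_i^{-1}+\hat H_i\,\partial_xE_i\,E_i^{-1}\hat H_i^{-1}\big)dx.
\end{equation}
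So $A$ is rational in $z$. The \textit{coefficients of $A$} are the entries of the matrices in its partial fraction decomposition.

\subsection{}
Let $d'$ be the differential with respect to $t$ at fixed $z$. Following \cite{JMU}, we put
\[
\omega=-\sum_{i=0}^p\res_{x=0}\tr\big(\hat H_i^{-1}\partial_x\hat H_i\;d'E_i\,E_i^{-1}\big)dx.
\]
This is a holomorphic $1$-form on $B\setminus\Theta$. It is closed if $\dim B=1$, and by \cite{JMU} it is closed in the situation of theorem \ref{several}. When it is closed, the \textit{tau function} is defined up to a constant factor by $d\log\tau=\omega$.

\subsection{}\label{radii}
Let $\eps_0,\dots,\eps_p$ be invertible holomorphic functions on $B$ with $|\arg\eps_i|\leq1$. Near $a_i$, we set $x=\eps_iw$. Thus $z=\phi_i(w)$, where
\[
\phi_0(w)=\frac1{\eps_0w}\qquad\text{and}\qquad\phi_i(w)=a_i+\eps_iw\quad(i\geq1).
\]
We write $Q_i^\circ(w,t)=Q_i(\eps_iw,t)$ and
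\[
E_i^\circ(w,t)=\eps_i^{-L_i}E_i(\eps_iw,t)=w^{L_i}(\eps_iw)^{N_i}e^{Q_i^\circ(w,t)}.
\]
We say that the $\eps_i$ are \textit{good radii} if the following conditions hold.
\begin{itemize}
\item[(R1)] For every $t$, the discs $\phi_i(\{|w|\leq3\})$ are pairwise disjoint.
\item[(R2)] For every $i$, there are constants $\eta,\Lambda>0$ and $\theta_0<\dots<\theta_\ell=\theta_0+2\pi$ such that every difference $q$ of $Q_i^\circ$ satisfies $\theta_{\nu+1}-\theta_\nu<\pi/\mu(q)$ for $0\leq\nu<\ell$, and
\[
|\re q(w,t)|\geq\Lambda|w|^{-\mu(q)}
\]
whenever $t\in B$, $0<|w|\leq3$ and $|\arg w-\theta_\nu|\leq\eta$ for some $\nu$.
\item[(R3)] There is a constant $\zeta\in\C^*$ such that, for every $t$, the half-lines $a_i(t)+\R_{\geq0}\zeta$, $1\leq i\leq p$, are pairwise disjoint.
\end{itemize}
We always take $2\eta$ smaller than the gaps $\theta_{\nu+1}-\theta_\nu$. If we multiply good radii by a small positive constant, they remain good with the same $\theta_\nu$ and $\eta$, and $\Lambda$ becomes as large as we wish.

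Near any point $t_0\in B$, small positive constants are good radii. To see this, choose directions $\theta_\nu$ in which the leading terms of the differences at $t_0$ have non zero real part, and choose $\zeta$ parallel to none of the $a_i(t_0)-a_j(t_0)$.

\subsection{}\label{sizes}
Suppose good radii are given. Let $\partial$ be a real tangent vector at a point $t\in B$. A dot denotes the derivative along $\partial$ at fixed $w$, and a prime denotes the derivative in $w$. The derivative along $\partial$ at fixed $z$ is then
\[
D=\partial-\xi_i\,\partial_w,\qquad \xi_i=\frac{\dot\phi_i}{\phi_i'}=\frac{\dot a_i+\dot\eps_iw}{\eps_i},
\]
with the convention $\dot a_0=0$. We write $\|Q_i^\circ\|$ for the largest modulus of a coefficient of $Q_i^\circ$. The letters $R$ and $v$ stand for any numbers such that
\[
R\geq1+\sum_i\big(|\log\eps_i|^2+\|Q_i^\circ\|\big),\qquad
v\geq\sum_i\Big(\frac{|\dot a_i|+|\dot\eps_i|}{|\eps_i|}+\frac{\|\dot Q_i^\circ\|}{R}\Big).
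\]
The letter $C$ stands for positive constants which may depend on the family and on the functions $\eps_i$, but not on $t$, $\partial$, $R$ or $v$.

\section{Preliminaries on local models in the case of good radii}
In this section, we fix an isomonodromic family, good radii and a pole $a_i$. We omit the index $i$ when possible. We also fix a branch of $Y$ as a function of $(\log w,t)$, for $0<|w|\leq3$.

\subsection{Stokes matrices}
\begin{lemma}\label{constant}
There are constant matrices $\Gamma_0,\dots,\Gamma_{\ell-1}$ such that $H_\nu:=Y\Gamma_\nu E^{-1}$ is asymptotic to $\hat H$ for $\arg w$ near $[\theta_\nu,\theta_{\nu+1}]$, locally uniformly in $t\in B\setminus\Theta$.
\end{lemma}
\begin{proof}
Let $I\subset[\theta_\nu,\theta_{\nu+1}]$ be a closed interval. Let $\St(I,t)$ be the group of constant matrices $S$ such that $E(S-1)E^{-1}$ is asymptotic to $0$ for $\arg w$ near $I$. If $q_1,\dots,q_n$ are the entries of $Q^\circ$, this means that $(S-1)_{\alpha\beta}=0$ unless $q_\alpha-q_\beta$ is a difference whose leading term has negative real part on $I$. So $\St(I,t)$ is a connected unipotent group. For $t\notin\Theta$, let $\mathcal G(I,t)$ be the set of constant matrices $\Gamma$ such that $Y\Gamma E^{-1}$ is asymptotic to $\hat H(\cdot,t)$ near $I$. It is either empty or a coset of $\St(I,t)$.

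We first show that it is not empty. By \ref{families} (b), it suffices to treat the case where $I=I_1\cup I_2$, $I_1\cap I_2=\{\theta\}$, and there are elements $\Gamma^{(j)}\in\mathcal G(I_j,t)$. The real part of a leading term vanishes at most once on $I$. If it is negative at $\theta$, it is therefore negative on $I_1$ or on $I_2$. Hence the Lie algebra of $\St(\{\theta\},t)$ is the sum of those of $\St(I_1,t)$ and $\St(I_2,t)$. The product $\St(I_1,t)\St(I_2,t)$ is thus open in $\St(\{\theta\},t)$. It is also closed, being an orbit of a unipotent group in an affine variety. So we can write $\Gamma^{(2)}=\Gamma^{(1)}S^{(1)}S^{(2)}$ with $S^{(j)}\in\St(I_j,t)$, and $\Gamma^{(1)}S^{(1)}$ lies in $\mathcal G(I,t)$.

Now take $I=[\theta_\nu,\theta_{\nu+1}]$. A leading term has negative real part on $I$ if and only if it does at both ends. By (R2), the group $\St(I,t)$ does not depend on $t$. Let $\Gamma\in\mathcal G(I,t_0)$ and $\theta\in I$. Then $\Gamma$ is the product of a matrix given by \ref{families} (b) and an element of $\St(\{\theta\},t_0)$. Negativity is an open condition, so the expansion of $Y\Gamma E^{-1}$ holds uniformly near $(\theta,t_0)$. Hence the coset $\mathcal G(I,t)$ is locally constant in $t$. Since $B\setminus\Theta$ is connected, it is constant.
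\end{proof}
We view the $H_\nu$ as functions on sectors of the punctured disc, indexed by $\nu$ modulo $\ell$. Since $Y$ and $E$ have constant monodromy, there are constant matrices $S_\nu$ such that $H_\nu=H_{\nu-1}ES_\nu E^{-1}$ near the ray $\arg w=\theta_\nu$. They do not change when $\eps$ is multiplied by a positive constant. Put
\[
J_\nu=E^\circ S_\nu(E^\circ)^{-1}.
\]
If $Q=0$, then $J_\nu=1$. Otherwise $N=0$, and by (R2) every non zero entry $(S_\nu-1)_{\alpha\beta}$ satisfies $\re(q_\alpha-q_\beta)\leq-\Lambda|w|^{-\mu(q_\alpha-q_\beta)}$ near the ray. So for every $k\geq0$, on the set $0<|w|\leq3$, $|\arg w-\theta_\nu|\leq\eta$, we have
\begin{equation}\label{jumps}
\|J_\nu-1\|\leq c_k(\Lambda)|w|^k,\qquad\|\dot J_\nu\|\leq c_k(\Lambda)\,\|\dot Q^\circ\|\,|w|^k.
\end{equation}
Here $c_k(\Lambda)$ does not depend on $t$, and tends to $0$ as $\Lambda\to\infty$.

\subsection{A bounded local model}\label{model}
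The next statement is a uniform version of the Malgrange--Sibuya theorem for small jumps; compare \cite{Sib}.
\begin{proposition}\label{parametrix}
After multiplying $\eps$ by a small positive constant, there are invertible matrices $\Phi_\nu(w,t)$, holomorphic for
\[
0<|w|<3,\qquad\theta_\nu-\eta<\arg w<\theta_{\nu+1}+\eta,\qquad t\in B,
\]
and a series $\hat\Phi\in\GL_n(\mathcal O(B)[[w]])$, such that
\begin{enumerate}
\item $\Phi_\nu=\Phi_{\nu-1}J_\nu$ near $\arg w=\theta_\nu$, and $\Phi_\nu$ is asymptotic to $\hat\Phi$ uniformly in $t$;
\item $\|\Phi_\nu^{\pm1}\|\leq C$ and $\|\dot\Phi_\nu\|\leq C\|\dot Q^\circ\|$;
\item each coefficient of $\hat\Phi^{\pm1}$ is bounded on $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\eta/3]$ and to $0$ on $[2\eta/3,\infty)$. On the sector $\theta_\nu\leq\arg w\leq\theta_{\nu+1}$, put
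\[
P_\nu=1+\chi(\arg w-\theta_\nu)(J_\nu-1),\qquad\Xi=\frac{\partial P_\nu}{\partial\bar w}\,P_\nu^{-1}.
\]
For large $\Lambda$ we have $\|P_\nu-1\|\leq1/2$. The matrix $\Xi$ vanishes near the rays. By \eqref{jumps}, it is continuous on the disc $|w|\leq3$, and $\Xi$, $\dot\Xi$ satisfy bounds of the form \eqref{jumps}.

Let $\mathcal C$ be the Cauchy transform on this disc,
\[
\mathcal Cg(w)=\frac1\pi\iint_{|y|<3}\frac{g(y)}{w-y}\,d^2y.
\]
It is bounded for the supremum norm, and $\partial\,\mathcal Cg/\partial\bar w=g$. For large $\Lambda$, the equation
\[
U=1-\mathcal C(U\Xi)
\]
is solved by a Neumann series. The solution is holomorphic in $t$ and satisfies $\|U-1\|\leq1/2$. Differentiating the equation gives $\|\dot U\|\leq C\|\dot Q^\circ\|$. Expanding the Cauchy kernel gives, for every $k\geq1$,
\[
U(w)=1+\sum_{j<k}\frac{w^j}{\pi}\iint_{|y|<3}\frac{U\Xi}{y^{j+1}}\,d^2y\;-\;w^k\,\mathcal C(y^{-k}U\Xi)(w).
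\]
So $U$ has a uniform asymptotic expansion $\hat\Phi$ with bounded coefficients, and $\|\hat\Phi(0)-1\|\leq1/2$. This proves (3).

The matrix $\Phi_\nu=UP_\nu$ is killed by $\partial/\partial\bar w$, so it is holomorphic. Near the ray $\arg w=\theta_\nu$, the matrix $U$ is holomorphic, and we have $\Phi_{\nu-1}=U$ and $\Phi_\nu=UJ_\nu$. We extend $\Phi_\nu$ to the larger sector by $\Phi_{\nu-1}J_\nu$ on one side and by $\Phi_{\nu+1}J_{\nu+1}^{-1}$ on the other. Then (1) and (2) follow from \eqref{jumps}.
\end{proof}
From now on, good radii are supposed to have been reduced so that \ref{parametrix} holds at every pole. Put
\[
\Psi_\nu=\Phi_\nu E^\circ,\qquad G=Y\Gamma_\nu\Psi_\nu^{-1}=H_\nu\,\eps^L\,\Phi_\nu^{-1}.
\]
By \ref{parametrix} (1), $G$ does not depend on $\nu$. It has an invertible limit at $w=0$, locally uniformly in $t$. So it is holomorphic and invertible on $\{|w|<3\}\times(B\setminus\Theta)$, and
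\begin{equation}\label{factor}
\hat H(\eps w,t)\,\eps^L=G(w,t)\,\hat\Phi(w,t).
\end{equation}
We have no bound on $G$ at this stage. What we do have is
\begin{equation}\label{boundPsi}
\|\Psi_\nu^{\pm1}\|\leq e^{CR}\qquad\text{for }1/2\leq|w|<3.
\end{equation}

\subsection{Variation of the local model}
Put $M_i^\circ=DE^\circ\,(E^\circ)^{-1}$ and
\begin{equation}\label{defMi}
M_i=D\Psi_\nu\,\Psi_\nu^{-1}=D\Phi_\nu\,\Phi_\nu^{-1}+\Phi_\nu M_i^\circ\Phi_\nu^{-1}.
\end{equation}
Consecutive $\Psi_\nu$ differ by constant right factors, so $M_i$ is single valued on the punctured disc.
\begin{lemma}\label{variation}
The matrix $M_i$ is meromorphic at $w=0$, and $\|M_i\|\leq CvR$ on the circle $|w|=1$. Moreover,
\[
\Big|\,\omega(\partial)+\sum_i\res_{w=0}\tr\big(G_i^{-1}G_i'M_i\big)dw\,\Big|\leq CvR.
\]
\end{lemma}
\begin{proof}
Since $N=0$ or $Q=0$, we have
\[
M_i^\circ=w^L\Big(\frac{\dot\eps}{\eps}N+\dot Q^\circ-\xi_i\Big(\frac{L+N}{w}+(Q^\circ)'\Big)\Big)w^{-L}.
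\]
This is a Laurent polynomial of bounded degree. Its norm on the unit circle is at most $CvR$, and the same bound follows for its coefficients. By Cauchy's inequality, $\|\Phi_\nu'\|\leq C$ on the arc $|w|=1$, $\theta_\nu\leq\arg w\leq\theta_{\nu+1}$. The bound for $M_i$ then follows from \ref{parametrix} (2).

As $w\to0$ with $\theta_\nu\leq\arg w\leq\theta_{\nu+1}$, the first term on the right of \eqref{defMi} stays bounded. So $M_i$ is meromorphic, with the same polar part as $\hat\Phi M_i^\circ\hat\Phi^{-1}$.

We have $DE\,E^{-1}=(\dot\eps/\eps)L+\eps^LM_i^\circ\eps^{-L}$, and the constant term contributes no residue to $\omega$. By \eqref{factor}, the contribution of $a_i$ to $-\omega(\partial)$ is therefore
\[
\res_{w=0}\tr\big(G^{-1}G'\,\hat\Phi M_i^\circ\hat\Phi^{-1}\big)dw+\res_{w=0}\tr\big(\hat\Phi^{-1}\hat\Phi'M_i^\circ\big)dw.
\]
In the first term we may replace $\hat\Phi M_i^\circ\hat\Phi^{-1}$ by $M_i$. The second has modulus at most $CvR$, by \ref{parametrix} (3).
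\end{proof}
The single valued matrix $M=DY\,Y^{-1}$ satisfies
\begin{equation}\label{DG}
DG_i=MG_i-G_iM_i
\end{equation}
near $a_i$. Hence $M$ is rational in $z$, with poles among $a_0,\dots,a_p$.

\section{Proof of theorems \ref{main} and \ref{refined}}

\subsection{Reduction to a differential inequality}\label{operator}
Fix good radii and $t\notin\Theta$. Let $\HH$ be the sum of $p+1$ copies of $L^2(\{|w|=1\},\C^n)$, one for each pole. The monomials $w^k\ee$, where $k\in\mathbb Z$ and $\ee$ runs over the standard basis of $(\C^n)^{p+1}$, form an orthonormal basis of $\HH$. Those with $k<0$ span a closed subspace $\HH_-$, and those with $k\geq0$ span $\HH_+$.

We choose the square roots $\sqrt{\phi_0'}=\sqrt{-1}/(\sqrt{\eps_0}\,w)$ and $\sqrt{\phi_i'}=\sqrt{\eps_i}$ for $i\geq1$. They satisfy
\begin{equation}\label{moebius}
\frac{\sqrt{\phi_i'(w)}\sqrt{\phi_i'(y)}}{\phi_i(w)-\phi_i(y)}=\frac1{w-y}.
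\end{equation}
Define
\[
Z_{ii}(w,y)=\frac{G_i(w)^{-1}G_i(y)-1}{w-y}
\]
and, for $i\neq j$,
\[
Z_{ij}(w,y)=G_i(w)^{-1}G_j(y)\,\frac{\sqrt{\phi_i'(w)}\sqrt{\phi_j'(y)}}{\phi_i(w)-\phi_j(y)}.
\]
By (R1), these matrices are holomorphic for $|w|,|y|<3$. They define an operator $Z:\HH_-\to\HH_+$, given on Laurent polynomials by
\[
(Zu)_i(w)=\sum_j\res_{y=0}Z_{ij}(w,y)u_j(y)\,dy.
\]
The matrix entries of $Z$ are the coefficients of $w^ky^l$ in the $Z_{ij}$. They are holomorphic in $t$, and they are $O(2^{-k-l})$ locally uniformly on $B\setminus\Theta$. So $Z$ is of trace class, and
\[
\mathcal N=\det(1+Z^*Z)^{1/2}
\]
is a smooth function on $B\setminus\Theta$ with $\mathcal N\geq\max(1,\|Z\|)$. By the Cauchy--Binet formula, $\mathcal N$ is the $\ell^2$ norm of the family of all finite minors of $Z$, the empty minor included.
\begin{lemma}\label{coefficients}
Each coefficient of $A$ has modulus at most $e^{CR}\mathcal N^2$.
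\end{lemma}
\begin{proof}
We have $G_0(0)^{-1}G_0(y)=1-yZ_{00}(0,y)$, and for $j\geq1$
\[
Z_{0j}(0,y)=\sqrt{-1}\,\sqrt{\eps_0}\sqrt{\eps_j}\;G_0(0)^{-1}G_j(y).
\]
In the same way, $Z_{j0}(w,0)$ determines $G_j(w)^{-1}G_0(0)$. By \ref{families} (c) and \eqref{factor}, we have $G_0(0)=\eps_0^{L_0}\hat\Phi_0(0)^{-1}$. So each Taylor coefficient of $G_j^{\pm1}$ has norm at most $e^{CR}\mathcal N$. By \eqref{factor} and \ref{parametrix} (3), a bound of the same form holds for any given coefficient of $\hat H_j^{\pm1}$. The coefficients of $\partial_xE_j\,E_j^{-1}$ have norm at most $e^{CR}$, and we conclude with \eqref{expansionA}.
\end{proof}
To prove our theorems, we therefore need an upper bound for $|\tau|\,\mathcal N$. It is provided by the following proposition, whose proof is postponed to \ref{proofkey}.
\begin{proposition}\label{key}
At every point of $B\setminus\Theta$, and for every real tangent vector $\partial$, we have
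\[
\big|\re\omega(\partial)+\partial\log\mathcal N\big|\leq CvR^2.
\]
\end{proposition}

\subsection{Extension across $\Theta$}
In the setting of \cite{JMU}, the next lemma goes back to \cite{Miwa}, \cite{Mal} and \cite{Pal}. We need it for all formal types.
\begin{lemma}\label{extension}
Consider an isomonodromic family over $B$ for which $\omega$ is closed. Then $\tau$ is single valued. For every coefficient $y$ of $A$, the functions $\tau$ and $\tau^2y$ extend holomorphically to $B$.
\end{lemma}
\begin{proof}
Near a given point of $B$, we use constant good radii. By \ref{key}, the closed form $\re\omega+d\log\mathcal N$ is then bounded near this point.

Suppose first that $B$ is a small disc and that $\Theta=\{0\}$. A bounded closed form on the punctured disc is the differential of a bounded function. So $|\tau|$ is single valued, and $|\tau|\,\mathcal N$ lies between two positive constants. Since $\mathcal N\geq1$, the function $\tau$ is bounded. Its monodromy is a constant of modulus $1$, so $\tau$ is the product of a unit and of $t^s$ for some real $s\geq0$. Hence $\mathcal N$ is comparable to $|t|^{-s}$. But $\mathcal N$ is the norm of a holomorphic map from the punctured disc to $\ell^2$, namely the family of minors of $Z$. This map has at most a pole at $0$, and $s$ is the order of the pole. So $s$ is an integer.

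In general, the fundamental group of $B\setminus\Theta$ is generated by conjugates of small loops drawn on discs transverse to $\Theta$. So $\tau$ is single valued. The function $\log(|\tau|\,\mathcal N)$ has bounded differential near each point of $\Theta$, hence is bounded there. By \ref{coefficients}, the functions $\tau$ and $\tau^2y$ are bounded there too, and Riemann's extension theorem applies.
\end{proof}
For any good radii, we now put $F=\log(|\tau|\,\mathcal N)$. Then \ref{coefficients} and \ref{key} read
\begin{equation}\label{summary}
|\tau|\leq e^F,\qquad|\tau^2y|\leq e^{2F+CR},\qquad|\partial F|\leq CvR^2.
\end{equation}

\subsection{The case of a sector}
We prove theorem \ref{refined}, and with it theorem \ref{main}. Put $\sigma=2\rho+\kappa$. By \ref{extension} and compactness, it is enough to prove the estimate for large $|t|$ in a thin sector $B$ around a given ray. After a rotation, we can suppose that this ray is $\arg t=0$. We claim that
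\[
\eps_i=c\,t^{-\delta_i}
\]
are good radii on $B$, if $c>0$ is small and $B$ is thin and far enough from the origin.

Condition (R1) follows from the first condition in the definition of an adapted tuple. On $B$, the argument of $a_i-a_j$ is close to a constant, which gives (R3). Let $q$ be a difference of $Q_i^\circ$, and put $\mu=\mu(q)$. By the second condition, there are $c_q\in\C^*$ and $d\geq0$ such that
\[
q(w,t)=c_q\,t^d\,(cw)^{-\mu}\big(1+u(w,t)\big),
\]
where $u$ is uniformly small for $0<|w|\leq3$ when $c$ is small and $|t|$ is large. Choose closely spaced directions $\theta_\nu$ in which none of the functions $c_qw^{-\mu(q)}$ has zero real part. Then (R2) holds for small $\eta$ and thin $B$. This proves the claim.

Since $\rho>0$, we can take $R=C|t|^\rho$. Let $\partial$ be a unit vector for the coordinate $\log t$. The coefficients of $Q_i^\circ$ are Puiseux series of degree at most $\rho$, so $\|\dot Q_i^\circ\|\leq CR$. Also $|\dot\eps_i/\eps_i|=|\delta_i|$ and $|\dot a_i/\eps_i|\leq C|t|^\kappa$. So we can take $v=C|t|^\kappa$, and \eqref{summary} gives
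\[
|dF|\leq C|t|^{\sigma}\,|d\log t|.
\]
We integrate from a base point, along paths which avoid the discrete set $\Theta$, and we get $F\leq C|t|^\sigma$. The bounds for $\tau$ and $\tau^2y$ follow from \eqref{summary}.

It remains to count the poles of $y$. Their number, with multiplicities, is at most twice the number of zeros of $\tau$. Choose $0<s<\sigma$ so small that $t\mapsto t^s$ sends the given sector into a closed subsector of the open right half-plane. As a function of $t^s$, the function $\tau$ is holomorphic on the closed half-plane outside a disc, and $\log|\tau|\leq C|t^s|^{\sigma/s}$ there. Since $\sigma/s>1$, Carleman's formula \cite[Ch.~V]{Lev} shows that $\tau$ has $O(r^{\sigma/s})$ zeros in the subsector with $|t^s|\leq r$. This is the required bound.

\subsection{Proof of \ref{key}}\label{proofkey}
Let $\Omega$ be the complement in $\PP^1$ of the discs $\phi_i(\{|w|<1\})$. It is a compact subset of $\C$. For a $\C^n$-valued function $f$ holomorphic near $\Omega$, put
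\[
\iota(f)=\Big(G_i(w)^{-1}f(\phi_i(w))\sqrt{\phi_i'(w)}\Big)_{0\leq i\leq p}\in\HH.
\]
Let $\mathcal R$ be the space of $\C^n$-valued rational functions with poles among $a_0,\dots,a_p$. To a Laurent polynomial $u\in\HH_-$, we attach
\[
f_u(z)=\sum_j\res_{y=0}\frac{G_j(y)u_j(y)\sqrt{\phi_j'(y)}}{z-\phi_j(y)}\,dy\;\in\mathcal R.
\]
By \eqref{moebius}, we have $\iota(f_u)=u+Zu$. If $f\in\mathcal R$ and $\iota(f)\in\HH_+$, then $f$ has no pole and vanishes at infinity, so $f=0$. Thus every element of $\mathcal R$ is of the form $f_u$, and the closure $W$ of $\iota(\mathcal R)$ is the graph of $Z$. By Runge's theorem, $W$ contains $\iota(f)$ for every $f$ holomorphic near $\Omega$.

Let $X$ be the operator which acts on the $i$-th summand of $\HH$ by
\[
\xi_i\,\partial_w+\tfrac12\xi_i'+M_i.
\]
We write $X_{+-}$ for its block from $\HH_-$ to $\HH_+$, and similarly for the other blocks. If $f\in\mathcal R$ depends holomorphically on $t$, then \eqref{DG} gives
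\[
\partial\,\iota(f)=X\iota(f)+\iota(Df-Mf),
\]
and $Df-Mf$ lies in $\mathcal R$. Take $f=f_u$ with $u$ constant. We find that $\dot Zu-X(u+Zu)$ lies in the graph of $Z$. This is the Riccati equation
\begin{equation}\label{riccati}
\dot Z=X_{+-}+X_{++}Z-ZX_{--}-ZX_{-+}Z.
\end{equation}

The function $\xi_i$ is affine in $w$, so $\xi_i\partial_w+\frac12\xi_i'$ preserves both $\HH_+$ and $\HH_-$. The block $X_{-+}$ thus comes from the polar parts of the $M_i$, and it has finite rank. Write $M_i=\sum M_{i,k}w^k$ and $Z_{ii}=\sum Z_{ii,kl}w^ky^l$. Then
\[
\tr(X_{-+}Z)=\sum_i\sum_{k,l\geq0}\tr(M_{i,-k-l-1}Z_{ii,kl})=\sum_i\res_{w=0}\tr\big(M_i(w)Z_{ii}(w,w)\big)dw.
\]
Since $Z_{ii}(w,w)=-G_i^{-1}G_i'$, lemma \ref{variation} gives
\begin{equation}\label{omegatrace}
|\omega(\partial)-\tr(X_{-+}Z)|\leq CvR.
\end{equation}

Let $\Pi$ be the orthogonal projection onto $W$ minus the orthogonal projection onto $\HH_-$. With $\Delta=(1+Z^*Z)^{-1}$, its matrix on $\HH_-\oplus\HH_+$ is
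\[
\Pi=\begin{pmatrix}\Delta-1&\Delta Z^*\\ Z\Delta&Z\Delta Z^*\end{pmatrix}.
\]
We have $\Delta Z^*=Z^*(1+ZZ^*)^{-1}$ and $\Delta Z^*Z=1-\Delta$. So each block of $\Pi$ is a product whose left factor is $Z$ or $Z^*$ and whose right factor is bounded. The entries of $Z$ decay geometrically, so $X\Pi$ is of trace class, and the cyclic permutations below are legitimate. Multiplying \eqref{riccati} by $\Delta Z^*$, we get
\begin{align*}
\tr(\dot Z\Delta Z^*)&=\tr(X_{+-}\Delta Z^*)+\tr(X_{++}Z\Delta Z^*)\\
&\qquad-\tr\big(X_{--}(1-\Delta)\big)-\tr\big(X_{-+}Z(1-\Delta)\big)\\
&=\tr(X\Pi)-\tr(X_{-+}Z).
\end{align*}
On the other hand, $\partial\log\mathcal N=\re\tr(\dot Z\Delta Z^*)$. Together with \eqref{omegatrace}, this gives
\begin{equation}\label{traceformula}
\big|\re\omega(\partial)+\partial\log\mathcal N\big|\leq|\tr(X\Pi)|+CvR.
\end{equation}
The operator $Z$ may be arbitrarily large, but $\Pi$ obeys the following a priori estimate, which we prove in \ref{proofapprox}.
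\begin{lemma}\label{approximation}
For every basis vector $w^k\ee$, we have
\[
\|\Pi(w^k\ee)\|\leq\min\big(1,\,e^{CR}\,2^{-|k|}\big).
\]
\end{lemma}
By \ref{variation}, the formal adjoint of $X$ satisfies $\|X^*(w^k\ee)\|\leq Cv(R+|k|)$. Computing the trace in the basis of monomials, we obtain
\begin{align*}
|\tr(X\Pi)|&\leq\sum_{k,\ee}\|\Pi(w^k\ee)\|\,\|X^*(w^k\ee)\|\\
&\leq Cv\sum_{k\geq0}(R+k)\min\big(1,e^{CR}2^{-k}\big)\leq CvR^2.
\end{align*}
In view of \eqref{traceformula}, this proves \ref{key}.

\subsection{Proof of \ref{approximation}}\label{proofapprox}
We have
\[
\|\Pi(w^k\ee)\|=\begin{cases}\dist(w^k\ee,W)&\text{if }k<0,\\ \dist(w^k\ee,W^\perp)&\text{if }k\geq0.\end{cases}
\]
Both distances are at most $1$. We first treat negative exponents, by solving a $\bar\partial$ equation in a metric adapted to the flat frames.

Cut the plane along the half-lines of (R3), and let $Y_*$ be a branch of $Y$ on the cut plane, continuous in $t$. Its jumps across the cuts are constant matrices. We claim that the trivial bundle on $\C\setminus\{a_1,\dots,a_p\}$ carries a smooth Hermitian metric $h$ such that
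\begin{equation}\label{metric}
C^{-1}|Y_*^{-1}f|\leq|f|_h\leq C|Y_*^{-1}f|,
\end{equation}
and whose curvature has norm at most $C\sum_{j\geq1}|z-a_j|^{-2}$.

For $p=0$, take $|f|_h=|Y_*^{-1}f|$. For $p\geq1$, let $d(z)$ be the distance from $z$ to $\{a_1,\dots,a_p\}$. Take a Whitney partition of unity $(\chi_\alpha)$, subordinate to discs with centre $z_\alpha$ and radius $d(z_\alpha)/2$. It has bounded overlap, and the first and second derivatives of the $\chi_\alpha$ are $O(d^{-1})$ and $O(d^{-2})$, with absolute constants. On each disc, choose a branch $Y_\alpha$ which agrees with $Y_*$ near some point, and put
\[
|f|_h^2=\sum_\alpha\chi_\alpha|Y_\alpha^{-1}f|^2.
\]
A general segment crosses each cut at most once. So the locally constant matrices $Y_\alpha^{-1}Y_*$ take their values in a finite set independent of $t$ and $\alpha$. This gives \eqref{metric}. In the frame $Y_\alpha$, the matrix of $h$ and its inverse are bounded, and the first and second derivatives of this matrix are $O(d^{-1})$ and $O(d^{-2})$. This gives the curvature bound.

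Next we compare $h$ with the frames $G_j$. Consider the radius of the disc $\phi_j(\{|w|<3\})$ on which $z-a_j$, or $z$ if $j=0$, lies in $-\R_{>0}\zeta$. It meets no cut. Fix a determination of $\arg x$ on it. Along this radius, the branch of $Y$ chosen in section~2 and $Y_*$ differ by a matrix independent of $t$. Since $|\arg\eps_j|\leq1$, every point with $\theta_0\leq\arg w\leq\theta_\ell$ is joined to the radius by a circular arc of bounded angle. Such an arc crosses the cuts a bounded number of times. We have $G_j^{-1}=\Psi_\nu\Gamma_\nu^{-1}Y^{-1}$, so \eqref{boundPsi} and \eqref{metric} give
\begin{equation}\label{compare}
e^{-CR}|f|_h\leq|G_j^{-1}f|\leq e^{CR}|f|_h\qquad\text{on }\phi_j(\{1/2<|w|<3\}).
\end{equation}

Let $\Omega_1\supset\Omega$ be the complement of the discs $\phi_j(\{|w|\leq1/2\})$. On $\Omega_1$, we have $|z|<2/|\eps_0|$ and $|\eps_j|/2<|z-a_j|<3/|\eps_0|$ for $j\geq1$. Put
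\[
\psi=|\eps_0z|^2+C_1\sum_{j=1}^p(\log|z-a_j|)^2.
\]
The Laplacian of $(\log|z|)^2$ is $2/|z|^2$. So for a large constant $C_1$, the curvature of $he^{-\psi}$ is at least $|\eps_0|^2\sqrt{-1}\,dz\wedge d\bar z$. Since $R\geq|\log\eps_j|^2$ for all $j$, we also have $0\leq\psi\leq CR$ on $\Omega_1$.

We use H\"ormander's theorem in the following form \cite[VIII.6.1]{Dem}. Suppose that a Hermitian holomorphic bundle on an open subset of $\C$ has curvature at least $c\sqrt{-1}\,dz\wedge d\bar z$, with $c>0$. Then for every square integrable section $g_1$, the equation $\partial g/\partial\bar z=g_1$ has a solution with $\|g\|^2\leq C_0c^{-1}\|g_1\|^2$, where $C_0$ is an absolute constant. In our situation, the solution satisfies
\begin{equation}\label{hormander}
\iint_{\Omega_1}|g|_h^2\leq e^{CR}\iint_{\Omega_1}|g_1|_h^2.
\end{equation}

Let $k\geq1$, and let $\ee$ be a basis vector in the $i$-th summand. Fix a smooth function $\chi(w)$ equal to $1$ for $|w|\leq2$ and to $0$ for $|w|\geq5/2$. Define $f_0$ on $\Omega_1$ by
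\[
f_0(\phi_i(w))=\chi(w)\,G_i(w)\,w^{-k}\ee\,\big/\sqrt{\phi_i'(w)}\qquad\text{for }1/2<|w|<3,
\]
and by $0$ elsewhere. The function $g_1=\partial f_0/\partial\bar z$ is supported in $\phi_i(\{2\leq|w|\leq5/2\})$. On the annuli $1/2<|w|<3$, the derivatives $\phi_j'$ and their inverses have modulus at most $e^{CR}$. So $|g_1|_h\leq e^{CR}2^{-k}$ by \eqref{compare}.

Let $g$ be the solution given by \eqref{hormander}. Then $f_0-g$ is holomorphic on $\Omega_1$, so $\iota(f_0-g)$ lies in $W$, and
\[
w^{-k}\ee-\iota(f_0-g)=\Big(G_j^{-1}\,g(\phi_j)\sqrt{\phi_j'}\Big)_{0\leq j\leq p}.
\]
Each component on the right is holomorphic for $1/2<|w|<2$. By \eqref{compare} and \eqref{hormander}, its $L^2$ norm on this annulus is at most $e^{CR}2^{-k}$. The mean value inequality gives a bound of the same form on the unit circle. Hence
\begin{equation}\label{negative}
\dist(w^{-k}\ee,W)\leq e^{CR}2^{-k}.
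\end{equation}

Non negative exponents are handled by duality. Let $W^\vee$ be the closed subspace defined like $W$, with each $G_j$ replaced by its inverse transpose. The proof of \eqref{negative} applies to $W^\vee$, since \eqref{boundPsi} and the constancy of the jumps are preserved by inverse transposition. Consider the bilinear form
\[
b(s,s^\vee)=\sum_j\frac1{2\pi\sqrt{-1}}\oint_{|w|=1}{}^ts_j\,s_j^\vee\,dw
\]
on $\HH$. It has norm $1$. If $s\in W$ and $s^\vee\in W^\vee$ come from rational functions $f$ and $f^\vee$, then $b(s,s^\vee)$ is the sum of all the residues of ${}^tf\,f^\vee dz$, which is zero. So $b$ vanishes on $W\times W^\vee$. For $k\geq0$, the scalar product of $s$ with $w^k\ee$ equals $b(s,w^{-k-1}\ee)$. Therefore
\[
\dist(w^k\ee,W^\perp)=\sup_{s\in W,\ \|s\|=1}|b(s,w^{-k-1}\ee)|\leq\dist(w^{-k-1}\ee,W^\vee)\leq e^{CR}2^{-k}.
\]
This proves \ref{approximation}, and completes the proof of theorems \ref{main} and \ref{refined}.

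\section{Several times}
We turn to theorem \ref{several}. Its proof treats the size of the discs as an extra variable. Let $B$ be the set of $(t,\lambda)\in\C^m\times\C$ such that
\[
|\lambda|>1/2,\qquad|\arg\lambda|<\eta_1,\qquad\|T_{i,k}\|<2|\lambda|^{(r_i-k)/r_i}\quad(1\leq k<r_i),
\]
where $\eta_1>0$ is small. This set is contractible, and we pull the family back to it. Put $\eps_i=c\lambda^{-1/r_i}$ if $r_i\geq2$, and $\eps_i=c$ otherwise. For $r_i\geq2$, we have
\[
Q_i^\circ=\lambda\Big(T_{i,r_i}(cw)^{-r_i}+\sum_{k<r_i}\frac{T_{i,k}}{\lambda^{(r_i-k)/r_i}}(cw)^{-k}\Big).
\]
The matrices in the last sum have norm less than $2$, and $T_{i,r_i}$ is constant with distinct eigenvalues. For $r_i\leq1$, the matrix $Q_i^\circ$ does not depend on $(t,\lambda)$. So (R2) holds when $c$ and $\eta_1$ are small. The poles are fixed, so (R1) and (R3) hold too. We can take $R=C|\lambda|$.

Fix $t^*\notin\Theta$ whose components have norm less than $1$. Let $t\notin\Theta$. We join $(t^*,1)$ to $(t,\langle t\rangle)$ in two steps.

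First, we keep $t^*$ fixed and let $\lambda$ increase from $1$ to $\langle t\rangle$. For $\partial=\partial/\partial\lambda$, we can take $v=C/\lambda$. By \eqref{summary}, the function $F$ increases by at most $C\langle t\rangle^2$.

Then we keep $\lambda=\langle t\rangle$ fixed and run along the segment from $t^*$ to $t$ in unit time. We make small detours around $\Theta$, inside the complex line through these two points. On this path we can take $v=C$, so $F$ again increases by at most $C\langle t\rangle^2$.

Hence $F(t,\langle t\rangle)\leq C\langle t\rangle^2$. By \eqref{summary}, the estimate of theorem \ref{several} holds outside $\Theta$. By \ref{extension} and continuity, it holds everywhere.

\section{Growth and algebraic values}

\subsection{}\label{bombieri}
We use the following theorem of Bombieri \cite{Bom}. Let $K$ be a number field, and let $f_1,\dots,f_s$ be meromorphic functions of finite order on $\C^m$. Suppose that the ring $K[f_1,\dots,f_s]$ is stable under the partial derivatives and has transcendence degree at least $m+1$ over $K$. Then the points at which all the $f_j$ are defined and take values in $K$ lie on an algebraic hypersurface.

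\subsection{Proof of theorem \ref{values}}
Let $\mathcal A$ be the $K$-algebra generated by the coordinates of $t$ and the coefficients of $A$. By theorem \ref{several}, these generators are quotients of entire functions of finite order. A meromorphic function on $\C^m$ which is algebraic over $\C(t)$ is rational. So $\mathcal A$ has transcendence degree at least $m+1$. By \ref{bombieri}, it remains to check that $\mathcal A$ is stable under the partial derivatives.

Let $\partial$ be the derivative with respect to the $\alpha$-th entry of $T_{i,k}$, where $k<r:=r_i$. Put $M=\partial Y\,Y^{-1}$. We have
\[
\partial A=\partial_zM+[M,A],
\]
so it suffices to show that the coefficients of $M$ lie in $\mathcal A$.

Let $\pi_\alpha$ be the $\alpha$-th diagonal matrix unit, and put $P=\hat H_i\pi_\alpha\hat H_i^{-1}$. In the setting of \cite{JMU}, the matrix $L_i$ is diagonal. So $M-x^{-k}P=\partial\hat H_i\,\hat H_i^{-1}$ at $a_i$, and $M=\partial\hat H_j\,\hat H_j^{-1}$ at the other poles. By \ref{families} (c), the series $\partial\hat H_0\,\hat H_0^{-1}$ vanishes at $x=0$. Hence $M$ is the polar part of $x^{-k}P$, with the constant term included if $i=0$. Since $k<r$, the matrix $M$ is determined by $P$ modulo $x^r$.

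Write $A\,dz=x^{-r-1}\tilde A\,dx$ near $a_i$. The Taylor coefficients of $\tilde A$ have entries in $\mathcal A$. Let $\lambda_1,\dots,\lambda_n\in K[t][x]$ be the entries of $x^{r+1}\partial_xQ_i$. Their values at $x=0$ are distinct elements of $K$. By \eqref{expansionA},
\[
\tilde A\equiv\hat H_i\,\mathrm{diag}(\lambda_1,\dots,\lambda_n)\,\hat H_i^{-1}\pmod{x^r}.
\]
Lagrange interpolation then gives
\[
P\equiv\prod_{\beta\neq\alpha}\frac{\tilde A-\lambda_\beta}{\lambda_\alpha-\lambda_\beta}\pmod{x^r}.
\]
The denominators are units of $K[t][[x]]$, so the right-hand side has coefficients in $\mathcal A$. Thus $\mathcal A$ is stable under $\partial$, and theorem \ref{values} follows.

\end{document}
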